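# The Hitchin connection is integral and has nilpotent p-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Hitchin's flat projective connection on non-abelian theta functions of rank r, level k and arbitrary degree is defined over Z[1/(2r(k+r))]. Its p-curvature is projectively nilpotent at every prime p not dividing 2r(k+r). We compute the leading term of the p-curvature and show that, in genus at least 3, it is a differential operator of order exactly p+1. For an arbitrary simple simply connected group we prove nilpotence at almost all primes.

## 1. Introduction

### Setting

Fix integers $r\ge2$, $g\ge2$ and $k\ge1$ with $(r,g)\ne(2,2)$. Put
$$R=\mathbb Z[1/(2r(k+r))],\qquad n=(r^2-1)(g-1).$$
Let $S$ be a smooth affine $R$-scheme, $\mathcal C\to S$ a smooth projective family of geometrically connected curves of genus $g$, and $\Lambda$ a line bundle on $\mathcal C$ of any degree $d$. Let $\pi:\mathcal M\to S$ be the moduli scheme of stable bundles of rank $r$ and determinant $\Lambda$. It is smooth, with geometrically connected fibres of dimension $n$.

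Let $L$ be a line bundle on $\mathcal M$ of *level* $k$. This means that $L^{2r}\cong K^{-k}$ on each geometric fibre, where $K$ is the canonical bundle. The $j$-th power of the theta bundle has level $jr/\gcd(r,d)$. The Verlinde sheaf is $\mathcal V=\pi_*L$.

A *heat operator* over a vector field $v$ on $S$ is a differential operator $\nabla_v$ of order $\le2$ on $L$ such that $[\nabla_v,a]=v(a)$ for all $a\in\mathcal O_S$.

For a fibre $C$ with canonical bundle $\omega$, write $\kappa(v)\in H^1(C,\omega^{-1})$ for the Kodaira–Spencer class and $\langle\ ,\ \rangle$ for Serre duality. Cotangent vectors to the moduli space at $E$ are trace-free Higgs fields $\phi\in H^0(\mathrm{End}^0E\otimes\omega)$.

### Previous results

**Theorem 0 (known).** *Over $S_{\mathbb C}$, every vector field $v$ has a heat operator with second-order symbol*
$$q_v(E,\phi)=\tfrac{\gamma}{2}\,\langle\kappa(v),\operatorname{tr}\phi^2\rangle,\qquad \gamma=\pm\tfrac1{k+r}.\tag{1}$$
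*These operators define a flat projective connection on $\mathcal V_{\mathbb C}$.*

The sign of $\gamma$ depends on conventions. The theorem goes back to Hitchin [H2]; see [F, vGdJ] for algebraic treatments. Ran's main theorem [Ran, Corollaries 12.2 and 12.2 bis] gives the flat connection for all $r,d$ and $g\ge3$, by a Lie-theoretic method. For the heat operator with arbitrary determinant see [ST, §2] and [O].

The strongest previous arithmetic result is due to Baier, Bolognesi, Martens and Pauly [BBMP]. For trivial determinant they construct the connection in characteristic $p\nmid 2r(k+r)$, and they prove flatness for $p\ne3$. They propose the study of its $p$-curvature in [BBMP, §1.3].

For the Knizhnik–Zamolodchikov connection, which is the genus zero analogue, global nilpotence at rational level is known [EV], and the $p$-curvature is computed in a basic case in [VV]. In higher genus, Godfard [Go] established other properties expected of connections of geometric origin, and gave a geometric construction for the SO(3) modular functors. Where a geometric construction exists, Katz's theorem [K] gives nilpotence at almost all primes. I know of no previous result on the $p$-curvature for general rank, level and genus.

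### New results

In characteristic $p$, let $v^{[p]}$ be the $p$-th iterate of the derivation $v$. The *$p$-curvature* is the operator
$$\psi(v)=\nabla_v^{\,p}-\nabla_{v^{[p]}}$$
on the sheaf $L$. Changing the heat operators by functions on $S$ changes $\psi(v)$ by a function on $S$.

**Theorem A.**

**(a) Integrality.** *Every vector field on $S$ has a heat operator defined over $R$. It is unique up to $\mathcal O(S)$, has symbol (1), and satisfies $[\nabla_v,\nabla_w]-\nabla_{[v,w]}\in\mathcal O(S)$.*

*Now let $\Bbbk$ be algebraically closed of any positive characteristic $p\nmid2r(k+r)$, and let $v$ be a vector field on $S_\Bbbk$.*

**(b) Nilpotence.** *The operator $\psi(v)^{p^n}$ is multiplication by a function on $S_\Bbbk$. Thus on every closed fibre $\psi(v)$ is a scalar plus a nilpotent operator. If $r=2$ and $\kappa$ is everywhere surjective, then $\psi(v)^p$ is already a function on $S_\Bbbk$.*

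**(c) Leading term.** *On every closed fibre, $\psi(v)$ is locally represented by crystalline differential operators of order $\le p+1$ with symbol*
$$f_v(E,\phi)=\gamma\,\langle F^*\kappa(v),\operatorname{tr}\phi^{p+1}\rangle.\tag{2}$$
*Here $F$ is the absolute Frobenius of the curve. If $g\ge3$ and $\kappa(v)\neq0$ on that fibre, then $\psi(v)$, as an operator on $L$, has order exactly $p+1$.*

**Corollary.**

1. *The flat bundle $\mathrm{End}(\mathcal V_{\mathbb Q})$ is globally nilpotent in the sense of Katz.*
2. *Let $g\ge3$ and $\kappa(v)\ne0$. If the sections of $L$ generate $(p+1)$-jets along the fibres, then $\psi(v)$ is not scalar on $\mathcal V\otimes\Bbbk$. For fixed $p$, this applies to all sufficiently high powers of an ample bundle with $p\nmid k+r$.*

Part (a) refines Ran's theorem from $\mathbb C$ to $R$. After reduction modulo $p$, it extends [BBMP] to all degrees and gives flatness in characteristic 3. Parts (b) and (c) are the main results. Theorem B in §6 treats other groups. We do not claim that the connection is of geometric origin.

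The idea behind (b) is the following. The $p$-curvature lifts locally to crystalline differential operators, and the lifts differ by central elements given by the Kodaira–Spencer cocycle of $\mathcal M/S$. Properness of the Hitchin map forces a linear relation among the Frobenius powers of this class, with coefficients of positive degree. The corresponding central operators act by zero on $L$.

## 2. Differential operators on varieties of Hitchin type

In §§2–4, $\Bbbk$ is algebraically closed of characteristic $0$ or $p>2$.

Let $M$ be a smooth connected variety of dimension $n$. Put $X=T^*M$, and write $K$ both for the canonical bundle of $M$ and for its pullbacks. Fibre degree gives gradings
$$A:=\mathcal O(X)=\bigoplus_mA_m,\qquad H^1(X,\mathcal O)=\bigoplus_mH^1(M,\operatorname{Sym}^mT_M).$$
Take étale coordinates $x_i$ with dual fibre coordinates $y_i$. The Hamiltonian field of a function $f$ and the Liouville form are
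$$H_f=\sum_i(f_{y_i}\partial_{x_i}-f_{x_i}\partial_{y_i}),\qquad \lambda=\sum_i y_i\,dx_i.$$
If $f$ has degree $m$, then $\lambda(H_f)=mf$.

For a vector field $\zeta$ and a line bundle $N$ with transition functions $u_{\alpha\beta}$, put
$$\zeta\cdot N=[\zeta(u_{\alpha\beta})/u_{\alpha\beta}]\in H^1(\mathcal O).$$
This class is additive in $N$, and it vanishes if $\zeta$ lifts to a derivation of $N$. Define a derivation
$$c:A\to H^1(X,\mathcal O),\qquad c(f)=H_f\cdot K.$$

**Definition.** $M$ is *of Hitchin type* if the following hold.

* **(H1)** $X$ is open in a normal variety $Y$, with complement of codimension $\ge2$. Some power $K^m$, with $m\ne0$ in $\Bbbk$, extends to a line bundle on $Y$. The module $H^1(Y,\mathcal O)$ is Noetherian over $\mathcal O(Y)=A$.
* **(H2)** A dense subset of $X$ is a union of smooth Lagrangian subvarieties $U$ of the following kind. Each $U$ is open in an abelian variety $P$, with complement of codimension $\ge2$. The extension $K_P$ of $K|_U$ to $P$ has $\chi(K_P)\ne0$ in $\Bbbk$.

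For the rest of §2, assume that $M$ is of Hitchin type. Parts (i) and (ii) of the next lemma adapt an argument of Hitchin [H2].

**Lemma 1.**

(i) *For $f\in A$, the field $H_f$ is tangent to each $U$, and is the restriction of an invariant field on $P$. An invariant field $\zeta$ with $\zeta\cdot K|_U=0$ is zero.*

(ii) *If $c(f)=0$, then $df=0$.*

(iii) *In characteristic $p$, the set $c(A)$ lies in a Noetherian $A$-submodule of $H^1(X,\mathcal O)$ that is stable under the Frobenius map $\xi\mapsto\xi^p$.*

*Proof.* (i) The function $f|_U$ extends to $P$, so it is constant. Since $U$ is Lagrangian, $H_f$ is tangent to $U$. It extends to $P$ and is therefore invariant.

The restriction $H^1(P,\mathcal O)\to H^1(U,\mathcal O)$ is injective, by the codimension assumption. Up to sign, $\zeta\mapsto\zeta\cdot K_P$ is the differential of the homomorphism $P\to\widehat P$ defined by $K_P$. That homomorphism is an isogeny of degree $\chi(K_P)^2$ [M1, §16], so it is étale. The second assertion follows.

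(ii) By (i), $H_f$ vanishes along every $U$, hence everywhere.

(iii) By normality, $H_f$ extends to a derivation of $\mathcal O_Y$. So $c(f)=m^{-1}H_f\cdot K^m$ lies in the image of $H^1(Y,\mathcal O)$. This image is the required submodule. ∎

Let $D$ be the sheaf of crystalline differential operators on a line bundle $L$ over $M$. Locally $D=\bigoplus_I\mathcal O\,\partial^I$. It is filtered by order, with symbol maps $\sigma_m:D_{\le m}\to\operatorname{Sym}^mT_M$. In characteristic 0 it is the usual sheaf of differential operators.

In characteristic $p$, the kernel of the action of $D$ on $L$ is spanned by the $\partial^I$ with some $I_j\ge p$. In orders less than $p$, crystalline and ordinary differential operators coincide. By [BMR, §1.3], there is a ring isomorphism $\iota$ from $\operatorname{Sym}T_M$ onto the centre of $D$. In a trivialization of $L$ it is given by
$$\iota(a)=a^p\quad(a\in\mathcal O),\qquad \iota(\zeta)=\zeta^p-\zeta^{[p]}\quad(\zeta\in T_M).$$
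It is independent of the trivialization, because conjugation by a unit fixes the centre. For homogeneous $f$, the operator $\iota(f)$ has symbol $f^p$. If $f$ has positive degree, then $\iota(f)$ acts by zero on $L$.

Call $L$ *non-critical* if $N=L^2\otimes K^{-1}$ satisfies $N^a\cong K^b$ for integers $a,b$ that are nonzero in $\Bbbk$. Assume this for the rest of §2.

**Lemma 2.** *There is $\varepsilon\in\Bbbk^*$ with the following property. Let $(M_\alpha)$ be an open cover of $M$, and let $W_\alpha\in D_{\le m}(M_\alpha)$ have common symbol $f\in A_m$. Then*
$$[\sigma_{m-1}(W_\alpha-W_\beta)]=\varepsilon\,c(f).$$

*Proof.* This is the usual transposition argument; compare [F, ST]. After refining the cover, choose isomorphisms $L\cong K\otimes L^{-1}$ on each $M_\alpha$. Transposition then gives anti-automorphisms $\tau_\alpha$ of $D|_{M_\alpha}$, which act by $(-1)^j$ on symbols of degree $j$. On overlaps,
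$$\tau_\beta W=u_{\alpha\beta}^{-1}(\tau_\alpha W)\,u_{\alpha\beta},$$
where the $u_{\alpha\beta}$ are transition functions of $N^{\pm1}$.

Put $s_\alpha=\sigma_{m-1}(W_\alpha-(-1)^m\tau_\alpha W_\alpha)$. Then
$$\begin{aligned}s_\alpha-s_\beta&=2\sigma_{m-1}(W_\alpha-W_\beta)+(-1)^m\sigma_{m-1}(\tau_\beta W_\beta-\tau_\alpha W_\beta)\\&=2\sigma_{m-1}(W_\alpha-W_\beta)+H_f(u_{\alpha\beta})/u_{\alpha\beta}.\end{aligned}$$
Hence $\varepsilon=\pm b/2a$ works. ∎

**Lemma 3.** *We have $A_0=\Bbbk$. Moreover $H^0(M,D)=\Bbbk$ in characteristic $0$, and $H^0(M,D)=\iota(A)$ in characteristic $p$. In both cases every global section of $D$ acts on $L$ by a scalar.*

*Proof.* If $f\in A_0$, then $H_f$ kills functions pulled back from $M$, so $c(f)=0$. If $f$ is the symbol of a global operator of positive order, then $c(f)=0$ by Lemma 2. In either case $df=0$ by Lemma 1. This settles characteristic 0.

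In characteristic $p$, smoothness of $X$ gives $f=f_1^p$ with $f_1\in A$ homogeneous. An element of $A_0$ is thus a $p^j$-th power for every $j$, hence constant. For an operator of positive order, subtract $\iota(f_1)$ and induct on the order. ∎

For the rest of §2 the characteristic is $p$. A *central cochain* is a family $\Pi=(\Pi_\alpha)$ of sections of $D$ on an open cover such that
$$\Pi_\alpha-\Pi_\beta=\iota(\xi_{\alpha\beta}),\qquad \xi_{\alpha\beta}\in\operatorname{Sym}^{>0}T_M.$$
It has a class $[\Pi]=[\xi_{\alpha\beta}]\in H^1(X,\mathcal O)$. The actions of the $\Pi_\alpha$ glue to an operator $\overline\Pi$ on $L$. The class is additive in $\Pi$. Since the differences are central,
$$[\Pi^p]=[\Pi]^p,\qquad[\iota(a)\Pi]=a[\Pi]\quad(a\in A).\tag{3}$$
Furthermore,
$$[\Pi]=0\ \Longrightarrow\ \overline\Pi\text{ is a scalar}.\tag{4}$$
Indeed, write $\xi_{\alpha\beta}=b_\alpha-b_\beta$ with $b_\alpha\in\operatorname{Sym}^{>0}T_M$. The operators $\Pi_\alpha-\iota(b_\alpha)$ glue to a global section of $D$ that acts as $\overline\Pi$, and Lemma 3 applies.

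**Proposition 4.** *Let $\Pi$ be a central cochain whose class $\xi$ has degree 1 and lies in $c(A)$. Then $\overline\Pi^{\,p^n}$ is a scalar.*

*Proof.* By Lemma 1(iii), the ascending chain of modules $\sum_{i\le e}A\,\xi^{p^i}$ stabilizes. So for some $e\ge1$ there is a relation
$$\xi^{p^e}=\sum_{i<e}a_i\,\xi^{p^i}.$$
Taking the component of degree $p^e$, we may assume that $a_i$ is homogeneous of degree $p^e-p^i>0$. By (3), the central cochain
$$\Pi^{p^e}-\sum_{i<e}\iota(a_i)\,\Pi^{p^i}$$
has class zero. By (4), it acts on $L$ by a scalar, which we write as $t^{p^e}$. Each $\iota(a_i)$ acts by zero, so $(\overline\Pi-t)^{p^e}=0$.

The operator $\overline\Pi-t$ is linear over the sheaf of domains $\mathcal O_M^p$, over which $L$ is locally free of rank $p^n$. Since it is nilpotent, its $p^n$-th power is zero. Thus $\overline\Pi^{\,p^n}=t^{p^n}$. ∎

The next lemma is the local computation behind the restricted Poisson structures of Bezrukavnikov and Kaledin [BK].

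**Lemma 5.** *Let $Q$ be a local section of $D_{\le2}$ with symbol $q$. Then $Q^p-\iota(q)$ has order $\le p+1$, and its symbol in degree $p+1$ is $\lambda(H_q^{[p]})$.*

*Proof.* The operator $W=Q^p-\iota(q)$ has order less than $2p$. The map $\operatorname{ad}W=(\operatorname{ad}Q)^p$ raises order by at most $p$, and it induces $H_q^{[p]}$ on symbols.

Suppose that $W$ has order $m>p+1$ and symbol $w\neq0$. Then $H_w=0$, so $mw=\lambda(H_w)=0$. This is impossible, because $p<m<2p$.

So $W$ has order $\le p+1$. Its symbol $f$ in that degree satisfies $H_f=H_q^{[p]}$. Therefore $f=(p+1)f=\lambda(H_q^{[p]})$. ∎

**Lemma 6.** *Suppose that an operator on $L$ is locally represented by sections of $D_{\le p+1}$ with a common symbol $0\ne f\in A_{p+1}$. Then it has order exactly $p+1$.*

*Proof.* Otherwise, in every coordinate chart, each monomial of $f$ is divisible by some $y_j^p$. Then $f=\sum a_{ij}(x)\,y_iy_j^p$, so all second derivatives $f_{y_iy_j}$ vanish. It follows that the brackets $[H_f,\partial_{y_i}]$ are vertical.

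Hence $H_f$ acts by Lie bracket on $T_{X/M}$, and so on $\det T_{X/M}=K$. This gives $c(f)=0$, and $df=0$ by Lemma 1. But then $f=\lambda(H_f)=0$, a contradiction. ∎

## 3. The p-curvature of a heat operator

**Proposition 7.** *Let $\mathcal M\to S$ be a smooth surjective morphism of smooth $\Bbbk$-varieties, of relative dimension $n$, and let $L$ be a line bundle on $\mathcal M$. Call a closed point $s$ good if $\mathcal M_s$ is of Hitchin type and $L_s$ is non-critical. Assume that the good points are dense.*

(i) *A global $\mathcal O_S$-linear differential operator on $L$ of order $\le2$ is a function on $S$. In characteristic $0$ this holds for every order.*

(ii) *In characteristic $p$, let $\nabla_v$ and $\nabla_{v^{[p]}}$ be heat operators. Then $\psi(v)^{p^n}$ is a function on $S$.*

(iii) *In the situation of (ii), let $q$ be the second-order symbol of $\nabla_v$ on a good fibre. On that fibre, $\psi(v)$ is the action of a central cochain of order $\le p+1$, with class $\varepsilon c(q)$ and symbol $\lambda(H_q^{[p]})$.*

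*Proof.* First note that an $\mathcal O_S$-linear differential operator which is scalar on all good fibres is a function on $S$. Its coefficients of positive order vanish on a dense set, so it is a function on $\mathcal M$. The two pullbacks of this function to the reduced scheme $\mathcal M\times_S\mathcal M$ agree on a dense set. So it descends to $S$. Together with Lemma 3, this proves (i).

For (ii) and (iii), work with crystalline operators on the total space $\mathcal M$. Let $D_{\mathcal M/S}$ be the subring of relative operators. Choose an open cover on which $L$ is trivialized and $v$ lifts to vector fields $v_\alpha$. Write
$$\nabla_v=v_\alpha+Q_\alpha,$$
where $Q_\alpha\in D_{\mathcal M/S}$ has order $\le2$. Put $\xi_{\alpha\beta}=v_\beta-v_\alpha$. This is a vertical vector field, and it is the symbol of the first-order operator $Q_\alpha-Q_\beta$. On a good fibre, Lemma 2 gives
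$$[\xi_{\alpha\beta}]=\varepsilon\,c(q).\tag{5}$$

Jacobson's formula gives
$$(v_\alpha+Q_\alpha)^p=v_\alpha^p+Q_\alpha^p+\Gamma_\alpha.$$
Here $\Gamma_\alpha$ is a linear combination of terms obtained from $[v_\alpha,Q_\alpha]$ by taking $p-2$ further brackets with $v_\alpha$ or $Q_\alpha$. Bracketing with $v_\alpha$ preserves $D_{\mathcal M/S}$ and its filtration. Bracketing with $Q_\alpha$ raises order by at most one. So $\Gamma_\alpha$ is a relative operator of order $\le p$.

Since $v_\alpha^{[p]}$ lifts $v^{[p]}$, the operator
$$\Psi_\alpha:=\nabla_v^p-\nabla_{v^{[p]}}-\iota(v_\alpha)=Q_\alpha^p+\Gamma_\alpha+\bigl(v_\alpha^{[p]}-\nabla_{v^{[p]}}\bigr)$$
lies in $D_{\mathcal M/S}$. It equals $Q_\alpha^p$ modulo operators of order $\le p$. It acts on $L$ as $\psi(v)$, and
$$\Psi_\alpha-\Psi_\beta=\iota(\xi_{\alpha\beta}).$$

Restrict to a good fibre. Then $(\Psi_\alpha)$ is a central cochain with class (5). By Proposition 4, $\psi(v)^{p^n}$ is scalar on this fibre. This proves (ii).

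The cochain $(\Psi_\alpha-\iota(q))$ has the same class and the same action. By Lemma 5, it has the order and symbol stated in (iii). ∎

## 4. Moduli of vector bundles are of Hitchin type

**Proposition 8.** *Suppose that $2r\ne0$ in $\Bbbk$ and $(r-1)(g-1)\ge2$. Let $M$ be the moduli space of stable bundles of rank $r$ and determinant $\Lambda$ on a curve $C$ of genus $g$. Then $M$ is of Hitchin type.*

We use two standard facts, valid in every characteristic.

* Semistable Higgs bundles have a quasi-projective moduli space, and its characteristic polynomial map is proper [N].
* Let $\rho:\Sigma\to C$ be a smooth connected spectral curve. Then $\rho_*$ identifies families of line bundles on $\Sigma$ with families of Higgs bundles having that spectral curve. The Higgs field is multiplication by the tautological section $z\in H^0(\Sigma,\rho^*\omega)$. These Higgs bundles are stable. See [BNR] and [BB, §4].

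Let $Y$ be the space of stable trace-free Higgs bundles with determinant $\Lambda$. Since $r\neq0$ in $\Bbbk$, the trace-free obstruction spaces vanish, and $Y$ is smooth of pure dimension $2n$. It contains $X=T^*M$ as the locus where the underlying bundle is stable.

Let $\overline Y$ be the closure of $Y$ in the semistable moduli space. The Hitchin map
$$h:\overline Y\to B=\bigoplus_{i=2}^rH^0(C,\omega^i)$$
is proper, and $\dim B=n$.

### Step 1. Codimension estimates

We show that
$$\operatorname{codim}(Y\setminus X)\ge2,\qquad\operatorname{codim}(\overline Y\setminus Y)\ge3.\tag{6}$$
Such estimates are well known in characteristic 0 [F]. We give a proof that also works in characteristic $p$.

We may count without fixing determinant and trace. Indeed, $\operatorname{Pic}^0(C)\times H^0(\omega)$ preserves all the loci below, and it acts transitively on the possible determinants and traces.

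Put $n_0=r^2(g-1)$. The stack of stable Higgs bundles has dimension $2n_0+1$, and its moduli space has dimension $2n_0+2$. For a decomposition $r=r_1+\dots+r_l$ into $l\ge2$ positive parts, put
$$\delta=(g-1)\Bigl(r^2-\sum r_i^2\Bigr)-l+1.$$
Since $r^2-\sum r_i^2\ge2(r-1)+2(l-2)$, we have $\delta\ge2(r-1)(g-1)-1\ge3$.

*Strictly semistable Higgs bundles.* Their moduli points are direct sums of stable Higgs bundles of ranks $r_i$. These form loci of dimension at most
$$\sum_i(2r_i^2(g-1)+2)=2n_0+2-2\delta.$$
This proves the second inequality in (6).

*Higgs bundles with $E$ simple but not stable.* Such an $E$ has a subbundle $E'$ of some rank $0<s<r$ with $\deg\mathrm{Hom}(E/E',E')\ge0$. By Riemann–Roch, the stack of such extensions has dimension at most $n_0-s(r-s)(g-1)\le n_0-2$. The Higgs fields on a simple bundle form a space of dimension $n_0+1$. So this locus has codimension at least 2.

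*Higgs bundles with $E$ not simple.* Stratify by $h^0(\mathrm{End}E)$ and use
$$h^0(\mathrm{End}E\otimes\omega)=h^0(\mathrm{End}E)+n_0.$$
This shows that the locus has dimension at most $n_0+\dim\mathcal I$, where $\mathcal I$ is the stack of pairs $(E,\eta)$ with $\eta$ a non-scalar endomorphism of $E$.

The eigenvalues of $\eta$ are constant. Let $\prod_{j=1}^l(x-t_j)$ be its minimal polynomial at the generic point of $C$, so that $l\ge2$. The subbundles $E_i=\ker\prod_{j\le i}(\eta-t_j)$ form a flag, and $\eta$ acts by $t_i$ on $E_i/E_{i-1}$. Let $r_i$ be the rank of this quotient.

Let $\mathfrak p\subset\mathrm{End}E$ be the sheaf of endomorphisms preserving the flag, and $\mathfrak n\subset\mathfrak p$ the subsheaf acting by zero on the quotients. For fixed $t_i$, deformations of $(E,E_\bullet,\eta)$ are governed by the two-term complex $\operatorname{ad}\eta:\mathfrak p\to\mathfrak n$.

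By Jordan normal form, the generic centralizer of $\eta$ has dimension $\sum r_i^2=\operatorname{rk}(\mathfrak p/\mathfrak n)$, and it lies in $\mathfrak p$. So the differential of the complex is generically surjective, and $\mathbb H^2=0$. The stack of these triples therefore has dimension at most
$$h^1-h^0=-\chi(\mathfrak p/\mathfrak n)=(g-1)\sum r_i^2$$
at the points in question. Letting the $t_i$ vary adds at most $l$. So the corresponding Higgs locus has dimension at most
$$n_0+l+(g-1)\sum r_i^2=2n_0+1-\delta.$$

This proves (6). In particular $X$ is dense in $Y$, so $Y$ and $\overline Y$ are irreducible.

### Step 2. Condition (H1)

The bundle $K$ extends to $Y$, because $Y$ is smooth. Let $j:Y\to\overline Y$ be the inclusion. Since $Y$ is smooth with complement of codimension $\ge3$, Grothendieck's finiteness theorem [SGA2, VIII.2.3] shows that $j_*\mathcal O_Y$ and $R^1j_*\mathcal O_Y$ are coherent.

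By properness of $h$ and the Leray sequence, $H^1(Y,\mathcal O)$ is finitely generated over $\mathcal O(B)$. It is therefore Noetherian over $A$.

### Step 3. Condition (H2)

The general spectral curve is smooth and connected. An example is $z^r=b$, where $b\in H^0(\omega^r)$ has simple zeros.

For such a curve $\Sigma$, the fibre of $h$ is a fibre of the norm map $\operatorname{Nm}:\operatorname{Pic}\Sigma\to\operatorname{Pic}C$. This map is smooth, because $\operatorname{Nm}\circ\rho^*=r$. So the fibre is smooth, and each component $P$ is a translate of the $n$-dimensional Prym variety $P^0$. In particular $h$ is smooth along $P$. By (6), for a general fibre the open set $U=P\cap X$ has complement of codimension $\ge2$ in $P$.

The components of $h$ Poisson commute on $X$. In characteristic 0 this is Hitchin's theorem [H1]. In characteristic $p$ it follows by lifting $(C,\Lambda)$ to the Witt vectors and specializing. Hence $U$ is Lagrangian.

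It remains to compute $\chi(K_P)$. Let $\theta$ be the principal polarization of the Jacobian of $\Sigma$. Let $\mathcal N$ be a Poincaré bundle on $\Sigma\times P$, normalized at a point of $\Sigma$, and put $\mathcal E=(\rho\times1)_*\mathcal N$. Since $T_EM=H^1(\mathrm{End}^0E)$, we have $K_P=\det R\Gamma(\mathrm{End}\,\mathcal E)$.

The line bundle $\det\mathcal E$ is algebraically equivalent to the pullback of $\Lambda$. Also $\mathrm{ch}_2(\mathrm{End}\,\mathcal E)=2r\,\mathrm{ch}_2(\mathcal E)-c_1(\mathcal E)^2$. Grothendieck–Riemann–Roch therefore gives the numerical equivalences
$$K_P\equiv2r\det R\Gamma(\mathcal E)=2r\det R\Gamma(\mathcal N)\equiv-2r\,\theta|_P.$$

Consider the isogeny
$$P^0\times J(C)\to J(\Sigma),\qquad(x,y)\mapsto x+\rho^*y.$$
Its kernel embeds in $J(C)[r]$. Since $\operatorname{Nm}$ is dual to $\rho^*$, the pullback of $\theta$ is a product polarization. Taking Euler characteristics shows that $\chi(\theta|_P)$ divides $r^{2g}$. So $\chi(K_P)=(-2r)^n\chi(\theta|_P)$ is nonzero in $\Bbbk$. This proves Proposition 8. ∎

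## 5. Proof of Theorem A and the Corollary

On every geometric fibre of $\mathcal M\to S$ we have $(L^2\otimes K^{-1})^r\cong K^{-(k+r)}$. So $L$ is non-critical on all fibres. By Proposition 8, all closed points are good in the sense of Proposition 7, after base change to any algebraically closed field over $R$.

### Part (a)

Let $\mathcal D$ be the sheaf of $\mathcal O_S$-linear operators of order $\le2$ on $L$. It is locally free on $\mathcal M$, and its formation commutes with base change. Local heat operators over $v$ form a $\mathcal D$-torsor, with class $o(v)\in H^1(\mathcal M,\mathcal D)$. By Theorem 0 and flat base change, $o(v)$ is $\mathbb Z$-torsion.

Let $p\nmid2r(k+r)$, and consider the exact sequence
$$H^0(\mathcal D)\to H^0(\mathcal D/p)\to H^1(\mathcal D)\xrightarrow{\ p\ }H^1(\mathcal D).$$
Proposition 7(i), applied over $\overline{\mathbb F}_p$, gives $H^0(\mathcal D/p)=\mathcal O(S)/p$. So the first map is surjective, and $H^1(\mathcal D)$ has no $p$-torsion. All other primes are invertible in $R$. Hence $o(v)=0$, and a heat operator exists over $R$.

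The difference of two heat operators over $v$ is $\mathcal O_S$-linear, and so is $[\nabla_v,\nabla_w]-\nabla_{[v,w]}$. By Proposition 7(i), both are functions on the base after tensoring with $\mathbb C$. Since $\mathcal M$ and $\mathcal M\times_S\mathcal M$ are flat over $\mathbb Z$, they are functions on $\mathcal M$ that descend to $S$. Formula (1) holds over $R$ by the same flatness.

Taking linear combinations gives heat operators over all vector fields on $S_\Bbbk$. They are unique up to functions, by Proposition 7(i). In particular they agree with those of [BBMP] when $\Lambda$ is trivial.

### Part (b), first assertion

This is Proposition 7(ii). We return to rank two after proving (c).

### Part (c)

Fix a closed fibre, and write $\kappa=\kappa(v)$ and $q=q_v$. By Proposition 7(iii), we must compute $\lambda(H_q^{[p]})$. It suffices to do so on a general $U\subset P$.

The differential of the projection $U\to M$ is induced by
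$$H^1(\Sigma,\mathcal O)=H^1(C,\rho_*\mathcal O_\Sigma)\to H^1(C,\mathrm{End}E).$$
For $w\in H^1(C,\omega^{-j})$, this map sends $z^j\rho^*w$ to $w\phi^j$.

The class $\zeta=\gamma z\rho^*\kappa\in H^1(\Sigma,\mathcal O)$ has trace zero, so it defines an invariant vector field on $P$. Its projection to $T_EM$ is $\gamma\kappa\phi$. The projection of $H_q$ is the fibre derivative of (1), which is also $\gamma\kappa\phi$. So $H_q-\zeta$ kills the transition functions of $K$. Lemma 1(i) now gives $H_q|_U=\zeta$.

The $p$-th power operation on $\operatorname{Lie}\operatorname{Pic}\Sigma=H^1(\Sigma,\mathcal O)$ is the Frobenius map [M1, §15]. Since $\gamma\in\mathbb F_p$, we obtain
$$H_q^{[p]}|_U=\gamma\,z^p\rho^*F^*\kappa.$$
This field projects to $\gamma\,(F^*\kappa)\,\phi^p$. The Liouville form pairs the projection with $\phi$, which gives (2).

Now assume that $g\ge3$ and $\kappa\ne0$. By Lemma 6, it suffices to show that $f_v\ne0$.

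First, $F^*\kappa\ne0$. Indeed, tensor the exact sequence $0\to\mathcal O\to F_*\mathcal O\xrightarrow{d}F_*\omega$ with $\omega^{-1}$. The kernel of $F^*$ on $H^1(\omega^{-1})$ is then a subquotient of $H^0(\omega^{1-p})=0$.

Next, $f_v$ is the pullback of a polynomial function on $B$ under the dominant map $h$. Evaluate this function at the characteristic polynomial $z^{r-2}(z^2-b)$, where $b\in H^0(\omega^2)$. The value is
$$2\gamma\,\langle F^*\kappa,\ b^{(p+1)/2}\rangle.$$
Since $(p+1)/2<p$, pure powers span $\operatorname{Sym}^{(p+1)/2}H^0(\omega^2)$. This space surjects onto $H^0(\omega^{p+1})$, because $\deg\omega^2\ge2g+1$ and line bundles of such degree are normally generated [M2]. By Serre duality, the value above is nonzero for some $b$. This proves (c).

### Part (b) in rank two

Fix a closed fibre. For each vector field $w$, let $\Pi_w$ be the central cochain of Proposition 7(iii), so that $[\Pi_w]=\varepsilon c(q_w)$.

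The differences of the components of $\Pi_v$ are the operators $\iota(\xi_{\alpha\beta})$, whose symbols are $\xi_{\alpha\beta}^p$. Lemma 2 with $m=p+1$ therefore gives $[\Pi_v]^p=\varepsilon c(f_v)$.

Suppose that $r=2$ and $\kappa$ is surjective. Then suitable functions $q_{w_j}$ are linear coordinates on $B=H^0(\omega^2)$, and $f_v$ is a homogeneous polynomial in them. Since $c$ is a derivation,
$$[\Pi_v]^p=\sum_ja_j[\Pi_{w_j}],\qquad a_j\in A_{p-1}.$$
By (3) and (4), the cochain $\Pi_v^p-\sum_j\iota(a_j)\Pi_{w_j}$ acts by a scalar. Its action is $\psi(v)^p$. This holds on every closed fibre, so $\psi(v)^p$ is a function on $S_\Bbbk$. Theorem A is proved. ∎

### Proof of the Corollary

The sheaf $\mathcal V$ is coherent, because $\mathcal M$ has complement of codimension $\ge2$ in the projective moduli scheme of semistable bundles. It is locally free over $\mathbb Q$, hence after inverting finitely many primes.

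By (a), the operators $\operatorname{ad}\nabla_v$ define a flat connection on $\mathrm{End}(\mathcal V)$. Its $p$-curvature is $\operatorname{ad}\psi(v)$. Since $\mathcal V\otimes\Bbbk$ embeds in $\pi_*(L_\Bbbk)$, part (b) gives $(\operatorname{ad}\psi(v))^{p^n}=0$. The $p$-curvature operators of a flat connection commute, so the connection is nilpotent in the sense of [K, §5]. This proves (1).

For (2), suppose that $\psi(v)$ acts on $\mathcal V\otimes\Bbbk$ by a function $a$. On each fibre, $\psi(v)-a$ has order $\le p+1$ and kills sections that generate all $(p+1)$-jets. It is therefore zero, which contradicts (c). ∎

## 6. Other groups

Let $G$ be a split simple simply connected group over $\mathbb Q$. Consider a family of curves of genus $g\ge3$ over a smooth affine $\mathbb Q$-variety. Let $\mathcal M$ be the relative moduli space of regularly stable $G$-bundles, that is, stable bundles whose automorphism group is the centre of $G$. Its relative dimension is $n=(g-1)\dim G$.

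Let $L$ be a line bundle that is fibrewise a positive rational power of $K^{-1}$. Heat operators on $L$ exist over $\mathbb C$ [F, BMW]. They therefore exist over $\mathbb Q$, by flat base change for the obstruction class $o(v)$. Choose a model $\mathcal M\to S$ of these data over some ring $\mathbb Z[1/N]$.

**Theorem B.** *For almost all $p$, and every vector field $v$ on $S_{\overline{\mathbb F}_p}$, the operator $\psi(v)^{p^n}$ is a function on $S_{\overline{\mathbb F}_p}$.*

*Proof.* We use the following results of Faltings [F, §§II–III] for a complex curve of genus $\ge3$, with $M$ its moduli space of regularly stable $G$-bundles.

* The moduli space $Y$ of semistable $G$-Higgs bundles is normal. It contains $T^*M$ with complement of codimension $\ge2$.
* The Hitchin map $h:Y\to B$ is a proper map to an affine space. The components of its general fibres are abelian varieties, and they meet $T^*M$ in Lagrangian subvarieties.
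* A positive power of the determinant bundle $K^{-1}$ extends to an $h$-ample line bundle on $Y$.

We may assume that $S$ is irreducible. Embed its function field in $\mathbb C$, and apply these facts to the resulting complex curve. Ampleness gives $\chi(K_P)\ne0$.

All these data spread out over a finitely generated subring $R'\subset\mathbb C$ containing $\mathcal O(S)$. After localizing $R'$, the three properties hold on every geometric fibre. We may also invert the finitely many nonzero integers occurring in (H1), in (H2) and in the definition of non-criticality. Then every geometric fibre over $\operatorname{Spec}R'$ is of Hitchin type, with $L$ non-critical. The Noetherian condition in (H1) follows here from properness of $h$.

The image of $\operatorname{Spec}R'\to S$ contains a dense open subset of $S$. For almost all $p$, this subset is dense in the fibre over $p$. Proposition 7(ii) now applies. ∎

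## References

[BB] R. Bezrukavnikov, A. Braverman, *Geometric Langlands correspondence for D-modules in prime characteristic: the GL(n) case*, arXiv:math/0602255.

[BBMP] T. Baier, M. Bolognesi, J. Martens, C. Pauly, *The Hitchin connection in arbitrary characteristic*, J. Inst. Math. Jussieu 22 (2023); arXiv:2002.12288.

[BK] R. Bezrukavnikov, D. Kaledin, *Fedosov quantization in positive characteristic*, J. Amer. Math. Soc. 21 (2008).

[BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).

[BMW] I. Biswas, S. Mukhopadhyay, R. Wentworth, *A Hitchin connection on nonabelian theta functions for parabolic G-bundles*, J. reine angew. Math. 803 (2023).

[BNR] A. Beauville, M. S. Narasimhan, S. Ramanan, *Spectral curves and the generalised theta divisor*, J. reine angew. Math. 398 (1989).

[EV] P. Etingof, A. Varchenko, *p-curvature of periodic pencils of flat connections*, arXiv:2401.05652.

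[F] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[Go] P. Godfard, *Construction of Hodge structures on the SO(3) modular functors*, arXiv:2402.16804; *Hodge structures on conformal blocks*, arXiv:2406.07459; *Conformal blocks are quasi-geometric*, arXiv:2509.18393.

[H1] N. Hitchin, *Stable bundles and integrable systems*, Duke Math. J. 54 (1987).

[H2] N. Hitchin, *Flat connections and geometric quantization*, Comm. Math. Phys. 131 (1990).

[K] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[M1] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.

[M2] D. Mumford, *Varieties defined by quadratic equations*, in Questions on Algebraic Varieties, C.I.M.E., 1970.

[N] N. Nitsure, *Moduli space of semistable pairs on a curve*, Proc. London Math. Soc. 62 (1991).

[O] Z. Ouaras, *Parabolic Hitchin connection*, arXiv:2310.02813.

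[Ran] Z. Ran, *Jacobi cohomology, local geometry of moduli spaces, and Hitchin's connection*, arXiv preprint, August 2001.

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[ST] X. Sun, I-H. Tsai, *Hitchin's connection and differential operators with values in the determinant bundle*, arXiv:math/0309444.

[vGdJ] B. van Geemen, A. J. de Jong, *On Hitchin's connection*, J. Amer. Math. Soc. 11 (1998).

[VV] A. Varchenko, V. Vologodsky, *Finding all solutions to the KZ equations in characteristic p*, arXiv:2405.05159.
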